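\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\corrdeg}{\operatorname{corr.deg}}
\newcommand{\irr}{\operatorname{irr}}
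\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Correspondences between very general hypersurfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

The aim of this paper is to compute the correspondence degree between two very general hypersurfaces of general type, apart from finitely many values of the dimension and degree of a hypersurface.

Let $X$ and $Y$ be smooth complex projective $n$-folds. A \textit{correspondence} between them is an irreducible $n$-dimensional subvariety $Z\subseteq X\times Y$ mapping onto both. Lazarsfeld and Martin \cite{LM} introduced the invariant
\[
\corrdeg(X,Y)\ =\ \min_Z\ \deg(Z/X)\cdot\deg(Z/Y).
\]
Fibre products of coverings of $\PP^n$ show that it is at most the product $\irr(X)\cdot\irr(Y)$ of the degrees of irrationality. Theorem A of \cite{LM} says that equality holds for very general hypersurfaces in $\PP^{n+1}$ of degrees $d,e\ge 2n+2$, and that in this range every minimal correspondence is such a fibre product. We lower the threshold to $n+3$, the degree at which hypersurfaces become of general type.

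\begin{theoremalpha}\label{A}
There is an absolute constant $d_0$ with the following property. Let $n\ge3$, and let $X,Y\subseteq\PP^{n+1}$ be very general hypersurfaces of degrees $d,e\ge\max\{n+3,d_0\}$. Then $\irr(X)=d-1$, $\irr(Y)=e-1$, and
\[
\corrdeg(X,Y)\ =\ (d-1)(e-1).
\]
Every minimal correspondence is birationally a fibre product of coverings of $\PP^n$ if and only if $\max\{d,e\}\ge 2n$.
\end{theoremalpha}

\noindent For large $n$ this covers all hypersurfaces of general type. Together with \cite{LM}, it gives the formula whenever $d,e\ge n+3$ and the pairs $(n,d)$, $(n,e)$ avoid a finite list. We have not been able to remove this list, and the value of $d_0$ implicit in the proof is very large.

The equality $\irr(X)=d-1$ was proved for $d\ge 2n+1$ by Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite{BDELU}, following \cite{BCD}; see the survey \cite{CM}. Weaker lower bounds in smaller degrees are given in \cite{CS} and \cite{Fia}. Yang \cite{Yang} treated correspondences with $\PP^n$ for $d\ge2n+2$, and Banerjee \cite{Ban} obtained asymptotic results when $d\gg e\gg0$.

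Theorem \ref{A} follows from a classification in which $Y$ is arbitrary. Write $Z_y\subseteq X$ for the fibre of $Z$ over $y\in Y$.

\begin{theoremalpha}\label{B}
Fix a smooth projective variety $Y$ of dimension $n\ge3$, and let $X\subseteq\PP^{n+1}$ be a very general hypersurface of degree $d\ge\max\{n+3,d_0\}$. Let $Z$ be a correspondence with $\deg(Z/Y)\le 3d/2$. Then for general $y$ the set $Z_y$ spans a line $\ell_y$, and
\[
X\cdot\ell_y\ =\ Z_y+\epsilon\, w(y),\qquad \epsilon\in\{0,1,2\},
\]
where $w:Y\dra X$ has image of dimension at most one. If $\epsilon=2$, then this image is a curve $\Lambda$, the lines $\ell_y$ define a dominant map $\psi:Y\dra\PP(T_X|\Lambda)$, and
\[
\deg(Z/X)\ =\ (d-1)\cdot\deg\Lambda\cdot\deg\psi .
\]
\end{theoremalpha}

\noindent The case $\epsilon=2$ does occur when $d\le 2n-1$ (Example \ref{tangent}). So the inequality $\deg(Z/Y)\ge d-1$, on which the proof in \cite{LM} rests, is false in the new range.

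In \cite{BCD}, \cite{BDELU} and \cite{LM}, the collinearity of $Z_y$ is deduced from traces of canonical forms. When $d=n+3$ these show only that $Z_y$ is linearly dependent. We use instead the following statement about curves.

\begin{theoremalpha}\label{C}
Fix a smooth projective curve $\Gamma$, let $n\ge3$, and let $X\subseteq\PP^{n+1}$ be a very general hypersurface of degree $d\ge\max\{n+3,d_0\}$. Let $C\subseteq\Gamma\times X$ be an irreducible curve which is finite of degree at most $2d$ over $\Gamma$, and whose image in $X$ is a curve of degree greater than $d^2$. Then the general fibre of $C\to\Gamma$ fails to impose independent conditions on forms of degree $\lfloor 3d/4\rfloor$.
\end{theoremalpha}

As in the work of Clemens \cite{Cle}, Ein \cite{Ein} and Voisin \cite{Voi}, the starting point is that $C$ deforms with $X$. This bounds from above a Hilbert function of $C$, which we define by means of Harder--Narasimhan filtrations. Arguments in the style of Castelnuovo and Halphen bound it from below. The main new observation is that the two sides interact: each equation of $C$ of small height converts deformations of $C$ into growth of the Hilbert function.

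The lower bounds occupy \S1 and the upper bounds \S2. They are compared in \S3 to prove Theorem \ref{C}. Theorems \ref{B} and \ref{A} are deduced in \S4, and \S5 records what is left open.

We work over $\CC$. Having fixed a countable algebraically closed field $k\subseteq\CC$ over which $\Gamma$ or $Y$ is defined, we call $X=\{F=0\}$ very general if the coefficients of $F$ are algebraically independent over $k$. In Theorem \ref{A} the coefficients of both equations are jointly independent. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $d\to\infty$ and are uniform in all other data, including $n$.

\section{Hilbert functions over a curve}

Throughout this section $B$ is a smooth projective curve, $K=\CC(B)$, and $\mu$ is a positive integer. We write $S=\bigoplus S_j$ for the coordinate ring of $\PP^{n+1}$, and use $S_j$ also for the corresponding trivial bundle on $B$.

\subsection*{Slopes}
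For a coherent sheaf $\EE$ on $B$ put $\deg_\mu\EE=\deg\EE+\mu\rank\EE$. Call $\EE$ \textit{$\mu$-nef} if all its quotients have $\deg_\mu\ge0$. For a bundle, this says that the Harder--Narasimhan slopes are $\ge-\mu$. The property passes to quotients and extensions, and holds for torsion sheaves and for globally generated ones. The tensor product of a $\mu$-nef and a $\mu'$-nef bundle is $(\mu+\mu')$-nef \cite[\S6.4]{PAG}. Let $\EE_{[\mu]}$ be the largest $\mu$-nef subsheaf of $\EE$. For a map $\alpha:\EE\to\FF$ set
\[
|\EE|_\mu=\deg_\mu\EE_{[\mu]}=\max_{\EE'\subseteq\EE}\deg_\mu\EE',
\qquad
\rk_\mu(\alpha)=|\EE|_\mu-|\ker\alpha|_\mu .
\]
When $B=\PP^1$, these are the dimension of $H^0(\EE(\mu-1))$ and the rank of $\alpha$ on that space. The following rules will be used without further comment.

\begin{lemma}\label{rules}
\textup{(i)} If $0\to\EE'\to\EE\to\EE''$ is exact, then $|\EE|_\mu\le|\EE'|_\mu+|\EE''|_\mu$.

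\textup{(ii)} Given $\alpha:\EE\to\FF$, $\beta:\FF\to\mathcal G$ and $\EE'\subseteq\EE$, one has
\begin{gather*}
\rk_\mu(\alpha)-|\ker\beta|_\mu\ \le\ \rk_\mu(\beta\alpha)\ \le\ \min\{\rk_\mu(\alpha),\rk_\mu(\beta)\},\\
\rk_\mu(\alpha)\le|\FF|_\mu,\qquad
\rk_\mu(\alpha)\le\rk_\mu(\alpha|\EE')+|\EE/\EE'|_\mu .
\end{gather*}

\textup{(iii)} The number $\rk_\mu(\alpha)$ is non-decreasing in $\mu$. It is unchanged if $\EE$ is replaced by $\EE_{[\mu]}$, or by its quotient by a $\mu$-nef subsheaf of $\ker\alpha$.
\end{lemma}

\begin{proof}
Part (i) follows from the additivity of $\deg_\mu$. For (ii), apply (i) to the evident sequences, among them $0\to\ker\beta\alpha\to\EE\oplus\ker\beta\to\FF$. For real $\mu$ the function $|\EE|_\mu$ is piecewise linear with right derivative $\rank\EE_{[\mu]}$, and $(\ker\alpha)_{[\mu]}\subseteq\EE_{[\mu]}$. This gives the monotonicity in (iii). The rest follows from closure under quotients and extensions.
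\end{proof}

\subsection*{Families}
By a \textit{family} over $B$ we mean a smooth irreducible projective variety $W$ of dimension $r\in\{1,2\}$ with a morphism
\[
(\pi,x):W\longrightarrow B\times\PP^{n+1}
\]
birational onto its image, such that $\pi$ is surjective and $L=x^*\OO(1)$ has $h=(L^r)>0$. We call $h$ the \textit{height}. Put
\[
I_j=\ker(S_j\to\pi_*L^j),\qquad J_j=(I_j)_{[\mu]},\qquad A_j=S_j/J_j .
\]
Then $J=\bigoplus J_j$ is a sheaf of ideals. The \textit{Hilbert function} of $W$ is
\[
f(j,\mu)\ =\ \rk_\mu(S_j\to\pi_*L^j)\ =\ \deg_\mu A_j .
\]
Let $\lambda,\lambda'\in S_1$ be very general, let $D\subseteq W$ be the divisor of $\lambda$, and set
\[
E_j=A_j/\lambda A_{j-1},\qquad g(j,\mu)=\rk_\mu\big(S_j\to\pi_*(L^j|D)\big).
\]
The kernel of $\lambda:A_{j-1}\to A_j$ lies in $I_{j-1}/J_{j-1}$, so it has $\deg_\mu\le0$. Moreover $E_j$ is globally generated, and the map defining $g$ factors through it. Hence
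\begin{equation}\label{incr}
f(j,\mu)-f(j-1,\mu)\ \ge\ \deg_\mu E_j\ \ge\ g(j,\mu).
\end{equation}

For the rest of the section $W$ is a curve. Let $\delta=\deg\pi$, and let $\rho(W/B)$ be the degree of the ramification divisor. Now $D$ consists of $h$ points in distinct fibres of $\pi$, and we regard $\OO_D$ as a sheaf on $B$.

\begin{lemma}\label{images}
For $j\ge0$ one has $|\pi_*L^j|_\mu\le jh+\delta\mu$ and
\[
|\pi_*(\omega_{W/B}\otimes L^j)|_\mu\le jh+\tfrac12\rho(W/B)+\delta\mu .
\]
If the general fibre imposes independent conditions in degree $j$ $($as it does for $j\ge\delta-1)$, then $\rho(W/B)\le2jh$ and
\[
|\pi_*L^j|_\mu=jh-\tfrac12\rho(W/B)+\delta\mu .
\]
\end{lemma}

\begin{proof}
On a Galois closure, $\pi_*\OO_W$ embeds in a trivial bundle. So it has no subsheaf of positive degree, and its dual $\pi_*\omega_{W/B}$ is nef, of degree $\frac12\rho(W/B)$. This gives the first two bounds for $j=0$, and restriction to $D$ gives them by induction. In the last situation $\pi_*L^j$ is generically generated by global sections, hence nef, and its degree is $jh-\frac12\rho(W/B)$.
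\end{proof}

The next lemma is a version of Castelnuovo's multiplication argument.

\begin{lemma}[\textbf{Products}]\label{products}
Let $\EE\to\pi_*L^j$ and $\EE'\to\pi_*L^{j'}$ be non-zero maps, chosen before $\lambda$, where $\EE$ is a $\mu$-nef and $\EE'$ a $\mu'$-nef bundle. Put $\gamma=\rk_\mu(\EE\to\OO_D)$.

\textup{(i)} One has $\rk_{\mu+\mu'}(\EE\otimes\EE'\to\OO_D)\ge\gamma$.

\textup{(ii)} If $\gamma\ge h/a$ for a positive integer $a$, then $\rk_{a\mu}(\EE^{\otimes a}\to\OO_D)=h$.
\end{lemma}

\begin{proof}
For $D'\subseteq D$ let $\EE_{D'}$ be the kernel of the surjection $\EE\to\OO_{D'}$, and let $\gamma(D')=|\EE|_\mu-|\EE_{D'}|_\mu$. This is an increasing integer-valued function, bounded by $\#D'$. It is submodular because of the sequence
\[
0\to\EE_{D'\cup D''}\to\EE_{D'}\oplus\EE_{D''}\to\EE_{D'\cap D''}.
\]
So it is the rank function of a matroid, and $D'$ is independent exactly when $\EE_{D'}$ is $\mu$-nef. A bundle containing a $\mu$-nef subsheaf of full rank is itself $\mu$-nef. Applying this to $\EE_{D'}\otimes\EE'$ for a basis $D'$ gives (i).

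Since $\lambda$ is very general, the matroid is invariant under the monodromy group of $D$, which is transitive. Averaging over the translates of a basis gives $\gamma(D')\ge\#D'\cdot\gamma/h\ge\#D'/a$ for all $D'$. By Edmonds' theorem \cite{Edm}, this condition implies that $D$ is a union of $a$ independent sets $D_i$. Then $\bigotimes\EE_{D_i}$ is an $a\mu$-nef subsheaf of full rank in the kernel of $\EE^{\otimes a}\to\OO_D$, which proves (ii).
\end{proof}

In particular $g$ is non-decreasing in both variables, and
\begin{equation}\label{cast}
g(j,\mu)\ge h/a\quad\Longrightarrow\quad g(i,a\mu)=h\ \text{ for all } i\ge aj .
\end{equation}

\subsection*{Finding a curve}
The generic fibre of $W$ is a closed point $z_W\in\PP^{n+1}_K$. We show that if $f$ grows slowly, then $z_W$ lies on a curve of small degree. The height of a curve $\Sigma\subseteq\PP^{n+1}_K$ is the number $(\OO(1)^2)$ computed on its closure in $B\times\PP^{n+1}$. We use the condition
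\begin{equation}\label{H}
\big(A/(\lambda,\lambda')\big)_m\ \text{ is a torsion sheaf.}\tag{$\mathrm H_m$}
\end{equation}

\begin{proposition}\label{curve}
Suppose that $x(W)$ lies on a hypersurface $X$ of degree $d$, and that \eqref{H} holds for some $m\ge6$ with $\delta\mu\le mh$. Then at least one of the following is true.

\textup{(a)} One has $f(j,\mu)\ge\big(\frac{j^2}{2d}-4m\big)h$ for $0\le j\le d$.

\textup{(b)} The point $z_W$ lies on a $K$-irreducible curve $\Sigma\subseteq X_K$ of degree $\le3h/\mu$ and height $\le h$, whose general hyperplane section imposes independent conditions in degree $m$.
\end{proposition}

\begin{proof}
For $j\ge m$, the zero locus $V_j\subseteq\PP_K^{n+1}$ of $J_j$ has dimension at most one. We first prove two claims.

\smallskip
\noindent\textit{Claim 1. If $j\ge m$ and $V_j$ contains an irreducible curve $\Sigma$ of degree $c$ and height $h_\Sigma$, then $\deg_\mu E_j\ge(j-m)h_\Sigma+\mu c$.}

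By \eqref{H}, the Hilbert function of the finite set $\Sigma\cap\{\lambda=0\}$ stops growing in degree $m$. So this set imposes independent conditions in degree $m$, and $\rank E_j\ge c$. Next consider the subsheaves $\FF_a=\lambda'^aE_{j-a}$ of $E_j$. For $a\le j-m$ the quotient $\FF_a/\FF_{a+1}$ is torsion. Restricting to the hyperplane section of the closure of $\Sigma$, we see that this quotient maps onto the structure sheaf of the $h_\Sigma$ points where $\lambda'$ also vanishes; these lie in distinct fibres. Each $\FF_a$ is globally generated, so $\deg E_j\ge(j-m)h_\Sigma$.

\smallskip
\noindent\textit{Claim 2. If $j\ge m$ and $z_W$ is isolated in $V_j$, then $\deg E_i\ge h$ for $i\ge j+m$.}

The argument is of a kind familiar from regularity bounds (compare \cite{BM}). Fix $z\in D$, let $\OO$ be the local ring of $B$ at $\pi(z)$, and write
\[
R=\OO\otimes S/(\lambda)=\OO[\lambda',y_1,\dots,y_n].
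\]
Let $\fra\subseteq R$ be generated by $J_1,\dots,J_j$. As $(z,\lambda,\lambda')$ varies, $\pi(z)$ and the pencil $\langle\lambda,\lambda'\rangle$ form a general pair. So \eqref{H} and Nakayama's lemma give $R_m\subseteq\fra+\lambda'R$.

Choose $P_\alpha\in\fra_j$ congruent modulo $\lambda'$ to the monomials $y^\alpha$ of degree $j$. Then $\fra_j$ is spanned by the $P_\alpha$ and $\lambda'(\fra:\lambda')_{j-1}$. Suppose that $\lambda'u\in\fra$ and $\deg u\ge j$. Modulo the ideal generated by $(\fra:\lambda')_{\le j}$, we may change $u$ so that $\lambda'u=\sum c_\alpha(y)P_\alpha$. Then $(c_\alpha)$ is a syzygy among the $y^\alpha$. Such syzygies are generated by linear ones, and a linear one applied to the $P_\alpha$ yields an element of $\lambda'(\fra:\lambda')_j$. So $u$ lies in the ideal generated by $(\fra:\lambda')_{\le j}$.

Since $R_m\cdot(\fra:\lambda')\subseteq\fra$, it follows that $\lambda':(R/\fra)_i\to(R/\fra)_{i+1}$ is bijective for $i\ge j+m$. Thus $(R/\fra)_i$ is the coordinate ring of the finite $\OO$-scheme $\operatorname{Proj}R/\fra$. Near a general point of the image of $W$, the zero locus of $J_1,\dots,J_j$ is set-theoretically that image. Hence $z$ is isolated in $\operatorname{Proj}R/\fra$. The corresponding Artinian factor gives a torsion element of $E_i$ that does not vanish at $z$. So $E_i$ has torsion at $h$ distinct points, and being globally generated it has degree at least $h$.

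\smallskip
Let $j^*$ be the largest $j\le d$ for which $z_W$ is not isolated in $V_j$. Suppose that $j^*\ge2m$, and choose an irreducible curve $\Sigma\subseteq V_{j^*}$ through $z_W$. Summing Claim 1 over $m<j\le2m$ and using \eqref{incr},
\[
\tfrac12m^2h_\Sigma+m\mu c\ \le\ f(2m,\mu)\ \le\ 2mh+\delta\mu\ \le\ 3mh .
\]
So if $\Sigma\subseteq X_K$, then (b) holds. Otherwise the image of $W$ is a component of the intersection of $B\times X$ with the closure of $\Sigma$, and $h\le dh_\Sigma$.

Thus if (b) fails, then whatever the value of $j^*$, the two claims give
\[
f(i,\mu)-f(i-1,\mu)\ge(i-m)h/d
\]
for all but $3m$ values of $i\le d$. The remaining increments are non-negative, and (a) follows.
\end{proof}

\begin{lemma}\label{gcd}
Let $s$ be a positive integer such that $q=6f(s,\mu)/(\mu s^2)$ is less than $s$. Then either $(\mathrm H_{2s})$ holds, or for every very general four-dimensional $U\subseteq S_1$ there is a line bundle $\QQ\subseteq I_i\cap\Sym^iU$ with $\deg\QQ\ge-\mu$ and $1\le i\le q$.
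\end{lemma}

\begin{proof}
The bundle $J'=(I_s\cap\Sym^sU)_{[\mu]}\subseteq J_s$ has corank at most $f(s,\mu)/\mu=qs^2/6$ in $\Sym^sU$, so it is non-zero. Let $Q$ be the greatest common divisor of its generic fibre, and let $i=\deg Q$. The corank is at least $\binom{s+3}3-\binom{s-i+3}3\ge is^2/6$, so $i\le q$.

Suppose that $i\ge1$, and let $\QQ\subseteq\Sym^iU$ be the line subbundle spanned by $Q$. By Gauss's lemma $J'\subseteq\QQ\otimes\Sym^{s-i}U$, whence $-\mu\le\deg\QQ\le0$. If $Q$ did not vanish at $z_W$, then $J'\otimes\QQ^{-1}$ would be a $\mu$-nef subsheaf of $I_{s-i}$. Multiplying by $\Sym^iU$ would produce elements of $J'$ without common factor, which is absurd. So $\QQ\subseteq I_i$.

Suppose that $i=0$, and take $U\ni\lambda,\lambda'$. Modulo $\lambda$ and $\lambda'$, the generic fibre of $J'$ contains two coprime binary forms of degree $s$, and these generate all binary forms of degree $2s$. So $u^{2s}$ vanishes generically in $A/(\lambda,\lambda')$ for very general $u\in S_1$. Such powers span $S_{2s}$.
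\end{proof}

\section{Deformations, following Clemens, Ein and Voisin}

We now fix $\Gamma$ and a very general $X=\{F=0\}$. Let $B\to\Gamma$ be a finite covering, not necessarily defined over $k$, and let $W$ be a family over $B$ with $x(W)\subseteq X$.

\subsection*{The basic inequality}
Choose coordinates $x_0,\dots,x_{n+1}$ generic over a countable field of definition of all these data. The coefficients of $F$ remain algebraically independent over $k$. So there are derivations $\partial_G$ of $\CC$ over $k$, depending linearly on $G\in S_d$, with $\partial_GF=G$. Extend them to $\OO_\Gamma$ so that they kill the functions defined over $k$, and then to $K$. By $\OO_B$-linearity, $\partial_G$ is defined for all local sections $G$ of $S_d$. It acts on forms through their coefficients.

Let $\KK\subseteq S_d$ be the sheaf of those $G$ for which $\partial_G$ preserves $\OO_B$. Locally, $\partial_G$ differs from a derivation of $\OO_B$ by a section of the pullback of $T_\Gamma$. Hence $\KK$ has colength at most $\rho(B/\Gamma)$.

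Let $N$ be the reflexive hull of the normal sheaf of $W\to B\times\PP^{n+1}$. For $G\in\KK$, smoothness of $W$ lets us extend $\partial_G|\CC$ locally to a derivation of $\OO_W$. Its difference with $\partial_G$ is a vector field along $W\to B\times\PP^{n+1}$, well defined modulo $T_W$. We obtain a map $v:\KK\to\pi_*N$ such that
\begin{equation}\label{chain}
(\partial_GP)|W=-dP\big(v(G)\big)\qquad\text{for every local section $P$ of $I_j$.}
\end{equation}

Projection by $(x_0,\dots,x_r)$ gives an exact sequence
\[
0\longrightarrow\bigoplus_{M=r+1}^{n+1}L\cdot\frac{\partial}{\partial x_M}\longrightarrow N\longrightarrow\omega_{W/B}\otimes L^{r+1}.
\]
Indeed, the center of the general projection misses $x(W)$. Away from codimension two its fibres are transverse to the saturation of $T_W$, so the sheaf on the left is saturated.

Let $\KK_r$ be the kernel of $\KK\to\pi_*(\omega_{W/B}\otimes L^{r+1})$. On it we can write $v=\sum_{M>r}\xi_M\,\partial/\partial x_M$ with $\xi_M:\KK_r\to\pi_*L$. For $r<M\le n+1$ define
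\[
\KK_M=\ker(\xi_M|\KK_{M-1}),\qquad \phi_M(\mu)=\rk_\mu(\xi_M|\KK_{M-1})\ \le\ |\pi_*L|_\mu .
\]
Taking $P=F$ in \eqref{chain} shows that $\KK_{n+1}\subseteq I_d$. Adding up the successive differences of $|\cdot|_\mu$ proves:

\begin{proposition}\label{basic}
One has
\[
f(d,\mu)\ \le\ \rho(B/\Gamma)+|\pi_*(\omega_{W/B}\otimes L^{r+1})|_\mu+\sum_{M=r+1}^{n+1}\phi_M(\mu). \qed
\]
\end{proposition}

\subsection*{Differentiating equations}
In this subsection $W$ is a curve. Write $S_j^{(M)}$ for the forms in $x_0,\dots,x_M$, and $I_j^{(M)}=I_j\cap S_j^{(M)}$. For a subsheaf $J'\subseteq I_j^{(M)}$, the rule $G\otimes P\mapsto\partial_GP$ is $\OO_B$-linear modulo $J'$. By \eqref{chain}, the composition
\begin{equation}\label{key}
\KK_{M-1}\otimes J'\longrightarrow S_j^{(M)}/J'\longrightarrow\pi_*L^j
\quad\text{is}\quad G\otimes P\mapsto-\,\xi_M(G)\,\frac{\partial P}{\partial x_M}.
\end{equation}

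\begin{lemma}\label{free}
Fix $j\ge1$. The inequality
\[
\phi_M(\mu)\ \le\ \rk_{2\mu}\big(S_j^{(M)}\to\OO_D\big)+\delta\mu
\]
holds for all but $\beta$ indices $M$, where $\binom{\beta+j-1}{j}\le f(j,\mu)/\mu$.
\end{lemma}

\begin{proof}
Take any $\beta$ indices with $\binom{\beta+j-1}{j}>f(j,\mu)/\mu$. We show that the inequality holds for one of them. By the definition of $f$, there is a non-zero $\mu$-nef sheaf $J'\subseteq I_i$, with $i\le j$, involving only the corresponding variables. Take $i$ minimal, and let $x_M$ be the last variable that occurs. The image of $J'$ under $\partial/\partial x_M$ is non-zero and $\mu$-nef, so it is not contained in $I_{i-1}$.

The map $\xi_M:(\KK_{M-1})_{[\mu]}\to\OO_D$ has $\rk_\mu\ge\phi_M(\mu)-|\pi_*\OO_W|_\mu\ge\phi_M(\mu)-\delta\mu$. Apply Lemma \ref{products}(i) to it and to $\partial/\partial x_M:J'\to\pi_*L^{i-1}$. By \eqref{key} the product factors through $S_i^{(M)}/J'$. This gives the inequality with $i$ in place of $j$, and hence with $j$.
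\end{proof}

\begin{lemma}\label{four}
Suppose that the second alternative of Lemma \ref{gcd} holds, and let $\mu'\ge\mu$. Then $\phi_M(\mu')\le2\mu'(q+1)^3$ for all but three indices $M$.
\end{lemma}

\begin{proof}
Let $U$ be spanned by any four of $x_2,\dots,x_{n+1}$. Choose $\QQ$ as in Lemma \ref{gcd} with $i$ minimal, and let $x_M$ be the last variable in it. As above, its $x_M$-derivative is not contained in $I_{i-1}$. So the map \eqref{key} for $J'=\QQ$ has kernel $\KK_M\otimes\QQ$, and therefore has $\rk_{2\mu'}\ge\phi_M(\mu')$. It factors through $\Sym^iU/\QQ$, and $|\Sym^iU/\QQ|_{2\mu'}\le2\mu'\binom{i+3}{3}$, which is at most $2\mu'(q+1)^3$.
\end{proof}

\subsection*{Curves of small degree do not move}
From now on we put $m=2\lceil d^{0.9}\rceil$ and assume $d\ge n+3$.

\begin{proposition}\label{constant}
Let $\Sigma\subseteq X$ be an irreducible curve over the algebraic closure of $\CC(\Gamma)$. Assume that it has degree $c\le3d^{1.01}$, that it has $\kappa\le d^{1.9}$ conjugates over $\CC(\Gamma)$, and that its general hyperplane section imposes independent conditions in degree $m$. If $d$ is large, then $\Sigma$ is defined over $\CC$.
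\end{proposition}

\begin{proof}
Let $\CC(B)$ be the field of definition of $\Sigma$ over $\CC(\Gamma)$, and let $W$ be a resolution of the closure of $\Sigma$ in $B\times X$. If $h=(L^2)$ is zero, then $x(W)$ is a curve and we are done. Assume that $h>0$, and take $\mu=h$. The divisor $D$ is a smooth irreducible curve. It is itself a family over $B$, of degree $c$ and height $h$.

We first bound the terms in Proposition \ref{basic}. The Chow form of $\Sigma$ makes $B$ a family over $\Gamma$, in some projective space, of degree $\kappa$ and height $h$. So Lemma \ref{images} gives
\[
\rho(B/\Gamma)\le2\kappa h,\qquad \rho(D/B)\le2mh .
\]
Since $\pi_*\OO_W=\OO_B$, restriction to $D$ gives $|\pi_*L|_\mu\le(c+2)h$. By Castelnuovo's bound the genus of $\Sigma$ is at most $mc$, so $\pi_*(\omega_{W/B}\otimes L^{-2m})=0$. Restricting repeatedly to $D$ and using Lemma \ref{images},
\[
|\pi_*(\omega_{W/B}\otimes L^3)|_\mu\le\sum_{i=-2m}^{2}|\pi_*(\omega_{D/B}\otimes L^i)|_\mu\le(2m+3)(2+m+c)h .
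\]
Altogether $f(d,\mu)\le(nc+o(d^2))h$.

In the other direction, $g(j,\mu)$ is the Hilbert function of the family $D$. Its quotient $A_m$ has rank at least $c$, so $g(m,\mu)\ge ch$. Each of its sheaves $E_j$ either has positive rank, or is torsion and maps onto a sheaf of length $h$. As $\mu=h$, in both cases $\deg_\mu E_j\ge h$. So \eqref{incr} for $D$ gives $g(j,\mu)\ge(c+j-m)h$ for $j\ge m$, and \eqref{incr} for $W$ gives
\[
f(d,\mu)\ \ge\ \big((d-m)c+\tfrac12(d-m)^2\big)h\ =\ \big(dc+\tfrac12d^2-o(d^2)\big)h .
\]
Since $d\ge n$, this is a contradiction.
\end{proof}

\section{Low degree coverings of a fixed curve}

This section proves Theorem \ref{C}. Replace $C$ by its normalization, and assume for a contradiction that its general fibre over $\Gamma$ imposes independent conditions in degree $t=\lfloor3d/4\rfloor$. Let $h=\deg L>d^2$ and $\rho=\rho(C/\Gamma)$, and set
\[
\mu_1=\lceil h/d^{1.01}\rceil,\qquad \mu_2=\lceil h/d^{1/2}\rceil .
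\]
We regard $W=C$ as a family in two ways: over $B=\Gamma$, where $\delta\le2d$, and over $B=C$, where $\delta=1$. Put $\sigma=\rho/2$ in the first case and $\sigma=\rho$ in the second. In both cases Proposition \ref{basic} and Lemma \ref{images} give
\begin{equation}\label{upper}
f(d,\mu)\le\sigma+2h+\delta\mu+\sum_{M=2}^{n+1}\phi_M(\mu),\qquad \phi_M(\mu)\le|\pi_*L|_\mu\le h+\delta\mu .
\end{equation}

\begin{proposition}\label{slow}
Let $B$ be $\Gamma$ or $C$, and suppose that $g(2,2\mu_1)\le h/40$. Then for some $\mu\in\{\mu_1,\mu_2\}$,
\[
f(d,\mu)\le\sigma+\Big(\frac d{40}+o(d)\Big)h,\qquad
f(j,\mu)\ge\Big(\frac{j^2}{2d}-o(d)\Big)h\quad(0\le j\le d).
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{gcd} with $s=m/2$, using $f(s,\mu)\le sh+\delta\mu$. For $\mu_1$ we have $q=O(d^{0.11})$. For $\mu_2$ we have $q<1$, so \eqref{H} holds for $\mu_2$.

If \eqref{H} holds for $\mu_1$, take $\mu=\mu_1$. By Lemma \ref{free} with $j=2$, all but $O(d^{0.51})$ indices have $\phi_M(\mu)\le(\frac1{40}+o(1))h$, and the others have $\phi_M(\mu)=O(h)$. If \eqref{H} fails for $\mu_1$, take $\mu=\mu_2$. By Lemma \ref{four}, all but three indices have $\phi_M(\mu)=O(d^{-0.17})h$, and the others have $\phi_M(\mu)=O(d^{1/2})h$. In either case \eqref{upper} gives the first inequality, and \eqref{H} holds for $\mu$.

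The second inequality will follow from Proposition \ref{curve} once we exclude a curve $\Sigma$ as in (b). Such a curve has degree $c\le3d^{1.01}$. Let $\nu\le c$ be the number of its geometric components. If $B=\Gamma$, each of them has $\nu$ conjugates over $\CC(\Gamma)$.

If $B=C$, each has at most $2d\nu$ conjugates, and we claim that $\nu^2\le2c$. In this case $z_W$ is a rational point, so it lies on all the components. Suppose $\nu\ge2$. Pass to a covering $B'\to B$ of degree $a$ over which the components are defined, and project two of them generically to $B'\times\PP^2$. We get distinct irreducible divisors, each of fibre degree $c/\nu$ and height $ah_\Sigma/\nu$, which share a section of height $ah$. Intersecting them with a hyperplane gives $ah\le2ach_\Sigma/\nu^2$. Since $h_\Sigma\le h$, the claim follows.

In both cases Proposition \ref{constant} applies to the components of $\Sigma$. So $\Sigma$ is defined over $\CC$, and it contains $x(C)$. This is impossible, because $x(C)$ has degree greater than $d^2$.
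\end{proof}

For the rest of the section let $\mu=80\mu_1$. Note that $d\mu=o(h)$. By \eqref{cast} and \eqref{incr}, for either choice of $B$,
\begin{equation}\label{fast}
g(2,2\mu_1)>h/40\quad\Longrightarrow\quad f(d,\mu)\ge(d-80)h .
\end{equation}

\subsection*{The ramification is small}
Take $B=\Gamma$. We show that $\rho=o(h)$.

Suppose first that $g(2,2\mu_1)\le h/40$. By Lemma \ref{images}, $f(t,\mu_i)\le th-\rho/2+o(d)h$ for $i=1,2$. Adding this to the upper bound in Proposition \ref{slow}, and using the lower bounds for $j=t$ and $j=d$, we find
\[
\frac{(d-t)^2}{2d}\ \le\ \frac d{40}+o(d).
\]
This is absurd, as the left side is at least $d/32$.

So $f(d,\mu)\ge(d-80)h$ by \eqref{fast}. Since $f(d,\mu)\le dh-\rho/2+\delta\mu$, we get $\rho=O(h)$. Now \eqref{upper} forces $|\pi_*L|_\mu\ge(1-o(1))h$. In particular
\[
\rk_\mu(\pi_*L\to\OO_D)=|\pi_*L|_\mu-|\pi_*\OO_C|_\mu\ge h/2 .
\]
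Apply Lemma \ref{products} to $(\pi_*L)_{[\mu]}$. It shows that $|\pi_*L^j|_{2\mu}-|\pi_*L^{j-1}|_{2\mu}=h$ for all $j\ge2$. Comparing with Lemma \ref{images} for large $j$, we obtain
\[
h-\rho/2+2\delta\mu=|\pi_*L|_{2\mu}\ge(1-o(1))h ,
\]
as required.

\subsection*{The sharp estimate}
Now take $B=C$, so that $\delta=1$ and $\sigma=o(h)$. The two conclusions of Proposition \ref{slow} are then incompatible for $j=d$. Hence $f(d,\mu)\ge(d-80)h$ by \eqref{fast}. By \eqref{upper},
\[
n\ge d-O(1)\qquad\text{and}\qquad\sum_M\big(h+\mu-\phi_M(\mu)\big)=O(h).
\]
Call $M$ \textit{full} if $\phi_M(\mu)\ge(1-d^{-1/2})h$. All but $O(d^{1/2})$ indices are full. We use this to eliminate the loss of $80h$.

\begin{lemma}\label{quadrics}
One has $f(2,3\mu)\ge(2-o(1))h$.
\end{lemma}

\begin{proof}
Let $\nu_M$ be the corank in $S_1^{(M)}$ of the image of $(I_2^{(M)})_{[\mu]}$ under $\partial/\partial x_M$. Put $f_M=\rk_\mu(S_2^{(M)}\to L^2)$. The kernel of $\partial/\partial x_M$ on $I_2^{(M)}$ is $I_2^{(M-1)}$, so
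\[
\mu(M+1)-(f_M-f_{M-1})=|I_2^{(M)}|_\mu-|I_2^{(M-1)}|_\mu\le\mu(M+1-\nu_M).
\]
Thus $\sum\nu_M\le f(2,\mu)/\mu=O(d^{1.01})$. We may therefore fix a full index $M\ge n/2$ with $\nu_M\le d^{0.1}$. Write $J'=(I_2^{(M)})_{[\mu]}$.

Lemma \ref{free}, applied with $j=1$ and with $\mu_2\ge\mu$, has $O(d^{1/2})$ exceptions. So its inequality holds for some full index $M'\le M$, and hence
\begin{equation}\label{linear}
\rk_{2\mu_2}\big(S_1^{(M)}\to L\big)\ge(1-o(1))h .
\end{equation}

Let $\NN$ be a line bundle of degree $-2\mu$. Then $J'\otimes\NN^{-1}$ is ample. An ample bundle on a complex curve becomes globally generated on some finite covering \cite{BP}. Pull back all sheaves and maps to such a covering, and divide degrees by the degree of the covering. This changes neither $|\cdot|$ nor $\rk$, since Harder--Narasimhan filtrations are preserved.

We can now choose $a=M+1-\nu_M$ maps $P_i:\NN\to J'$ whose $x_M$-derivatives define an injection $\NN^{\oplus a}\to S_1^{(M)}$. The cokernel is globally generated, so its $|\cdot|_{2\mu_2}$ equals $2a\mu+2\nu_M\mu_2=o(h)$. Let $L(-\Delta)$ be the image of $\NN^{\oplus a}\to L$. By \eqref{linear} we have $|L(-\Delta)|_{2\mu_2}\ge(1-o(1))h$, so $\deg\Delta=o(h)$.

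The $x_M$-derivatives of two general linear combinations of the $P_i$ already generate $L(-\Delta)$. Consider the resulting maps
\[
(\KK_{M-1}\otimes\NN)^{\oplus2}\xrightarrow{\ \xi_M\ }(L\otimes\NN)^{\oplus2}\longrightarrow L^2 .
\]
The first has $\rk_{3\mu}=2\phi_M(\mu)$. The kernel of the second is a line bundle of degree $\deg\Delta-4\mu$. So the composition has $\rk_{3\mu}\ge(2-o(1))h$. By \eqref{key} it factors through $S_2^{(M)}/J'\to L^2$, and the lemma follows.
\end{proof}

By the lemma,
\[
g(3,3\mu)\ge g(2,3\mu)\ge f(2,3\mu)-|L|_{3\mu}\ge(1-o(1))h .
\]
By \eqref{cast}, $g(j,6\mu)=h$ for $j\ge4$. Summing \eqref{incr} and comparing with \eqref{upper}, we arrive at
\[
(d-o(1))h\ \le\ f(d,6\mu)\ \le\ (n+2+o(1))h .
\]
Since $d\ge n+3$, this fails once $d$ exceeds an absolute constant. Theorem \ref{C} is proved. \qed

\section{The correspondence degree}

\subsection*{Proof of Theorem \ref{B}}
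Keep the notation $t=\lfloor3d/4\rfloor$.

\begin{lemma}\label{restrict}
Let $Z'\subseteq X\times Y$ be irreducible and generically finite of degree at most $2d$ onto $Y$. If its image in $X$ has dimension at least two, then for general $y$ the set $Z'_y$ fails to impose independent conditions in degree $t$.
\end{lemma}

\begin{proof}
Let $\Gamma\subseteq Y$ be a general complete intersection curve of high degree. By Bertini's theorem its inverse image $C\subseteq Z'$ is an irreducible curve. If the degree of $\Gamma$ is high enough, these curves pass through any prescribed number of general points of $Z'$. Curves of degree at most $d^2$ form a bounded family, so the image of a general $C$ in $X$ has degree greater than $d^2$. These conditions hold on a dense open set of curves $\Gamma$, so we can take $\Gamma$ defined over $k$ and meeting any given dense open subset of $Y$. Now apply Theorem \ref{C}.
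\end{proof}

The rest of the argument analyses the residual intersection, as in \cite{BDELU} and \cite{LM}. Let $Z$ be as in Theorem \ref{B}, so that $\#Z_y\le2t+1$. A minimal subset of $Z_y$ failing to impose independent conditions in degree $t$ satisfies the Cayley--Bacharach condition in that degree. By \cite[Lemma 2.4]{BCD}, such a set of at most $2t+1$ points is collinear and has at least $t+2$ elements. Only one line $\ell_y$ can contain $t+2$ points of $Z_y$. Since $Z$ is irreducible, $Z_y\subseteq\ell_y$.

The variety $X$ is not uniruled and $Z$ dominates it. So the general $\ell_y$ is not contained in $X$, and these lines form an $n$-dimensional family. Because $\#Z_y>d/2$, we have $X\cdot\ell_y=Z_y+R_y$, with $R_y$ disjoint from $Z_y$ and of degree less than $d/4$. Any set of that size imposes independent conditions in degree $t$. By Lemma \ref{restrict}, the points of $R_y$ therefore sweep out a locus of dimension at most one. If $R_y$ contained two distinct points, the family of lines would have dimension at most $2<n$. Hence $R_y=\epsilon\,w(y)$, with $w$ as stated.

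Suppose that $\epsilon\ge2$. The tangent lines to $X$ at one point form a family of dimension $n-1$. So the image of $w$ is a curve $\Lambda$, and $\psi$ is dominant. If $\epsilon\ge3$, the second fundamental form of $X$ vanishes along $\Lambda$. The Gauss map is then constant on $\Lambda$, which is impossible for a smooth hypersurface. Thus $\epsilon=2$.

Let $\widetilde\Lambda$ be the normalization of $\Lambda$, and consider
\[
Z_\Lambda=\Big\{(p,w)\in X\times\widetilde\Lambda\ \Big|\ \sum p_i\frac{\partial F}{\partial x_i}(w)=0\Big\}.
\]
This divisor is reduced and irreducible, because all hyperplane sections of $X$ are. It has degree $(d-1)\deg\Lambda$ over $X$. Sending $(p,w)$ to the line $\overline{wp}$ defines a map $Z_\Lambda\dra\PP(T_X|\Lambda)$, and $Z$ is birationally the pullback of this map under $\psi$. The formula for $\deg(Z/X)$ follows. \qed

\begin{example}[\textbf{Tangent lines along a line}]\label{tangent}
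If $d\le2n-1$, then $X$ contains a line $\Lambda$. Then $Z_\Lambda$ is a correspondence between $X$ and the rational variety $\PP(T_X|\Lambda)$, of degree $d-1$ over the first and $d-2$ over the second. This is the construction used classically to prove that cubics are unirational.
\end{example}

\subsection*{Proof of Theorem \ref{A}}
Apply Theorem \ref{B} to the graph of a covering $X\dra\PP^n$. It has degree one over $X$, so the case $\epsilon=2$ is excluded and $\irr(X)\ge d-1$. Projection from a point of $X$ gives equality. Likewise $\irr(Y)=e-1$, and so $\corrdeg(X,Y)\le(d-1)(e-1)$.

Let $Z$ be any correspondence between $X$ and $Y$, and suppose that $\deg(Z/Y)<d-1$. Then $\epsilon=2$ in Theorem \ref{B}. Since $H^1(Y,\OO_Y)=0$, the curve $\Lambda$ is rational, and so is $\PP(T_X|\Lambda)$. Therefore $\deg\psi\ge e-1$, and
\[
\deg(Z/X)\cdot\deg(Z/Y)\ \ge\ (d-1)(e-1)(d-2)\ >\ (d-1)(e-1).
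\]
The same holds with $X$ and $Y$ interchanged. This proves the formula. It also shows that every minimal correspondence has $\deg(Z/Y)=d-1$ and $\deg(Z/X)=e-1$.

Assume now that $\max\{d,e\}\ge2n$, say $d\ge2n$. By Voisin's theorem \cite{Voi}, a very general hypersurface of dimension $n\ge3$ and degree at least $2n$ contains no rational curve. For a minimal $Z$ we have $\epsilon=1$, and $w$ must be constant, equal to some $o\in X$. Then $Z$ is birationally the fibre product of projection from $o$ and the map $y\mapsto\ell_y$ to the $\PP^n$ of lines through $o$.

Assume finally that $d,e\le2n-1$. Then $X$ and $Y$ both contain lines. Projecting from these lines makes them birational to smooth plane curves $X_0$ and $Y_0$ over $\CC(\PP^{n-1})$, of degrees $d-1$ and $e-1$. A general divisor of type $(1,1)$ on $X_0\times Y_0$ is irreducible. It defines a correspondence $Z$ of degree $d-1$ over $Y$ and $e-1$ over $X$, which is thus minimal. The bilinear form defining $Z$ is non-degenerate and $Z_y$ spans a line, so $y\mapsto Z_y$ is generically injective. For a fibre product over $\PP^n$, this map would factor through a covering $Y\dra\PP^n$ of degree $e-1>1$. So $Z$ is not a fibre product. \qed

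\section{Questions and open problems}

Our estimates say nothing for small $d$, although we know of no counterexample to the formula there.

\begin{problem}
Prove that $\corrdeg(X,Y)=(d-1)(e-1)$ for all $d,e\ge n+3$, in the finitely many dimensions not fully covered by Theorem \ref{A} and \cite{LM}.
\end{problem}

In the proof of Theorem \ref{C}, the inequality $d\ge n+3$ is essential only at the last step. For $d=n+2$ the two bounds found there agree to leading order.

\begin{question}
Does the formula hold for very general Calabi--Yau hypersurfaces of large dimension?
\end{question}

\end{document}
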